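\documentclass[aps,prb,amsmath,amssymb,preprint]{revtex4-1}

\begin{document}
\title{Phonon localization in alloys with mass and force-constant disorder: An exact criterion for the upper band edge}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine exactly when the highest phonon modes of a random harmonic alloy are Anderson localized. The model has scalar displacements, finitely many species with masses $M_s$, and nearest-neighbor force constants $\phi_{st}$ fixed by the two species on a bond. The result holds in every dimension $d\ge2$ and for all positive masses, force constants and concentrations. Unless $\phi_{st}$ is proportional to the reduced mass of the pair $(s,t)$, an interval at the top of the spectrum consists of exponentially localized modes. Its averaged dynamical correlator decays as a stretched exponential, and its typical density of states vanishes. If $\phi_{st}$ is proportional to the reduced mass, the two kinds of disorder cancel. The top of the spectrum is then an exact image of the acoustic end of a dual alloy, and the correlator has a power-law lower bound. The proof uses a sequence of growing clusters and no effective medium. It covers binary alloys in which mass and stiffness act in opposite directions, where the monotonicity used in earlier proofs for two-valued disorder is absent.
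\end{abstract}

\maketitle

\section{Introduction}

Replacing one atom of a crystal by another changes the inertia of a site and the stiffness of every bond attached to it. In an alloy, mass disorder and force-constant (FC) disorder therefore come from the same random variables. Either can cause Anderson localization (AL) \cite{And}, but they may also work against each other. A light atom raises the local frequency, while weak bonds lower it.

Most of what is known about this competition is numerical or perturbative. Transfer-matrix and diagonalization studies have located mobility edges for random masses or random springs \cite{Pinski,MG}, and cross-correlations between the two have been treated in weakly disordered chains \cite{HG}. The itinerant coherent potential approximation includes both kinds of disorder, but describes averaged spectra \cite{ICPA}. Mondal, Berlijn, Jarrell and Vidhyadhiraja \cite{Mondal} extended the typical medium dynamical cluster approximation (TMDCA) to a binary alloy with three force constants. They found that mass and FC disorder mostly cooperate, although each can undo the localization caused by the other at some frequencies. Later cluster work treats several branches and spectral functions for mass disorder \cite{Multi,ZCM}. These calculations rest on an effective-medium ansatz and on particular parameter values, so they cannot decide whether the cancellation is ever complete.

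A rigorous treatment meets two obstacles. First, the disorder takes finitely many values, whereas the classical localization proofs require a continuous distribution \cite{FS,vDK,FK}. For a two-valued on-site potential, edge localization was proved in the continuum by Bourgain and Kenig \cite{BK}, on $\mathbb Z^2$ by Ding and Smart \cite{DS}, on $\mathbb Z^3$ by Li and Zhang \cite{LZ}, and recently on every $\mathbb Z^d$ by Li, Liu and Zhang \cite{LLZ}. Second, these lattice proofs use constant hopping and the fact that changing one site is a rank-one perturbation of definite sign. A substitution in an alloy changes $2d$ bonds, depends on the neighboring species, and can raise some frequencies while lowering others. For non-monotone Schr\"odinger potentials, Klopp and Nakamura found that the edge can have either a Lifshitz tail or a van Hove singularity, but their localization results assume a probability density \cite{KN}.

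The aims of this work are (i) to construct a cluster method that overcomes both obstacles, and (ii) to use it to answer three questions. (1) Does an alloy with mass and FC disorder have localized modes in the infinite-volume limit? (2) Can one kind of disorder cancel the other exactly at the upper band edge? (3) If so, for which parameters? We find that the upper edge is localized unless
\begin{equation}
\phi_{st}=\text{const}\times\frac{M_sM_t}{M_s+M_t}\qquad\text{for all species }s,t,
\label{matched}
\end{equation}
and that the cancellation does occur when Eq.~\eqref{matched} holds. To our knowledge, neither this criterion nor a proof of AL for the general alloy with $d\ge2$ has been given before.

The method is a multiscale analysis in the sense of Fr\"ohlich and Spencer \cite{FS}. The idea of removing resonances one at a time, using one influential place in each of a series of shells, is due to Imbrie \cite{Imbrie}. Liu, Shi and Zhang \cite{LSZ} developed it for a hierarchical model. Here we count decaying solutions instead of eigenvalues, which permits shells of constant width, and we replace monotonicity by an argument with two scatterers.

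Section II defines the model and develops the cluster method. Section III states and proves the criterion, and applies it to the alloys of Ref.~\onlinecite{Mondal}. Section IV summarizes what has and has not been established.

\section{Method}

We consider the scalar harmonic Hamiltonian on $\mathbb Z^d$, $d\ge2$,
\begin{equation}
H=\sum_x\frac{p_x^2}{2M_x}+\frac12\sum_{\langle xy\rangle}\phi_{xy}(q_x-q_y)^2 .
\end{equation}
The species $\sigma_x$ are drawn independently from a finite list, with concentrations at least $c_{\min}>0$. We set $M_x=M_{\sigma_x}$ and $\phi_{xy}=\phi_{\sigma_x\sigma_y}$, where $M_s>0$ and $\phi_{st}=\phi_{ts}>0$. The FC matrix $(\Phi q)_x=\sum_{y\sim x}\phi_{xy}(q_x-q_y)$ obeys the acoustic sum rule in every configuration. The dynamical matrix is $\mathcal D=M^{-1/2}\Phi M^{-1/2}$, with spectral parameter $\lambda=\omega^2$. Define
\begin{equation}
\lambda_{st}=2d\,\phi_{st}\Big(\frac1{M_s}+\frac1{M_t}\Big),\qquad \lambda_*=\max_{s,t}\lambda_{st}.
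\label{lst}
\end{equation}
The number $\lambda_{st}$ is the top of the spectrum of the crystal with $s$ on even sites and $t$ on odd sites. We call the alloy \emph{matched} if all $\lambda_{st}$ are equal, which is Eq.~\eqref{matched}.

Below, $|x|$ is the maximum norm, $\Lambda_R(x)=\{y:|y-x|\le R\}$ and $\Lambda_R=\Lambda_R(0)$. The scalar product is $(u,v)$, and $\mathbb E$ is the disorder average. In this section the constants $C,c>0$ depend only on $d$ and the alloy, and may change from line to line.

\medskip\noindent\textbf{1. Staggered form.}
Let $S$ be multiplication by $(-1)^{x_1+\dots+x_d}$, and put
\[
K=K(\lambda)=M^{-1/2}S(\lambda-\mathcal D)SM^{-1/2}.
\]
Then $\mathcal D\psi=\lambda\psi$ is equivalent to $Ku=0$, with $u=M^{1/2}S\psi$. The quadratic form of $K$ is $\lambda\sum_x u_x^2/M_x-\sum_{\langle xy\rangle}\phi_{xy}(u_x/M_x+u_y/M_y)^2$. Sharing each site term among its $2d$ bonds gives
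\begin{equation}
(u,Ku)=\sum_{\langle xy\rangle}\Big[\gamma_{xy}(u_x-u_y)^2+\frac{\lambda-\lambda_{xy}}{2d}\Big(\frac{u_x^2}{M_x}+\frac{u_y^2}{M_y}\Big)\Big],
\qquad \gamma_{xy}=\frac{\phi_{xy}}{M_xM_y},
\label{form}
\end{equation}
where $\lambda_{xy}=\lambda_{\sigma_x\sigma_y}$. At $\lambda_*$ every term is nonnegative, so $\mathcal D\le\lambda_*$. We call a bond \emph{pinned} if $\lambda_{xy}<\lambda_*$.

Arbitrarily large pieces of each crystal occur almost surely. The spectrum therefore contains the upper branch of a crystal with $\lambda_{st}=\lambda_*$, which is an interval ending at $\lambda_*$.

\medskip\noindent\textbf{2. Propagation.}
We need two standard consequences of the nonzero nearest-neighbor couplings (see, e.g., Refs.~\onlinecite{LZ,LSZ}), uniformly for $0\le\lambda\le\lambda_*$.

If $(Ku)_{x+e_1}=0$, then one of the sites $x'=x+e_1$, $x+2e_1$ or $x+e_1\pm e_i$ ($i\ge2$) has $|u_{x'}|\ge|u_x|/\Gamma$, where $\Gamma\ge2$ is a constant. We call $x\to x'$ a \emph{cone step}. Such steps exist in every coordinate direction.

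For any $f$ on $\Lambda_{R-1}(x)$ there is a $w$ on $\Lambda_R(x)$ with
\begin{equation}
Kw=f\ \text{ on }\Lambda_{R-1}(x),\qquad \max|w|\le e^{CR}\max|f|.
\label{march}
\end{equation}
To construct it, set $w=0$ on the first two layers and on the side faces. Then solve the equation at $y$ for $w_{y+e_1}$, layer by layer.

\subsection{The cluster $T$ matrix}

For the rest of Sec.~II the alloy is not matched. There are then species $s,t,s'$ with
\begin{equation}
\lambda_{st}=\lambda_*>\lambda_{s't}.
\label{triple}
\end{equation}
Indeed, take a row of the symmetric matrix $(\lambda_{st})$ that contains $\lambda_*$. If it is not constant, it supplies the triple. If it is constant, every row contains $\lambda_*$, and any nonconstant row will do. From now on, \emph{the crystal} has $s$ on even sites and $t$ on odd sites, and a \emph{substitution} replaces $s$ by $s'$ at an even site.

We take a large integer $\ell_0$ and set
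\begin{equation}
r=\lfloor\ell_0^{2/3}\rfloor,\qquad m=\ell_0^{-1/5},\qquad b=\lfloor\ell_0^{1/(6d+6)}\rfloor,\qquad I=[\lambda_*-\varepsilon,\lambda_*].
\end{equation}
We choose $\ell_0$ first, then the integer $k_0$ of step 9, and finally a small $\varepsilon>0$. Throughout, $\lambda\in I$.

\medskip\noindent\textbf{3. The smallest cluster.}
Let $\Lambda=\Lambda_{\ell_0-1}(x)$. For a configuration $\sigma$, let $G_\sigma$ be the inverse of the restriction $K_\sigma|_\Lambda$. By Eq.~\eqref{form} and the Dirichlet boundary condition, $K_\sigma|_\Lambda\ge c\ell_0^{-2}$ for every $\sigma$. This holds at $\lambda_*$, and hence on $I$ if $\varepsilon$ is small.

If $\tau$ differs from $\sigma$ only well inside $\Lambda$, define
\begin{equation}
V=K_\tau-K_\sigma,\qquad T_{\sigma\tau}=V-VG_\tau V,\qquad u^\tau=u-G_\sigma T_{\sigma\tau}u .
\end{equation}
Both $V$ and $T_{\sigma\tau}$ are supported on the changed sites and their neighbors, and $\|T_{\sigma\tau}\|\le C\ell_0^2$. With $f=K_\sigma|_\Lambda u$, the resolvent identity gives $u^\tau=G_\tau f$ and $(u,T_{\sigma\tau}u)=(f,(G_\sigma-G_\tau)f)$. It also gives
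\begin{equation}
T_{\sigma\tau}(1+G_\sigma V)=V,\qquad
(u,T_{\sigma\tau'}u)=(u,T_{\sigma\tau}u)+(u^\tau,T_{\tau\tau'}u^\tau).
\label{add}
\end{equation}

Call $x$ \emph{$0$-good} if every cube of radius $b$ in $\Lambda_{\ell_0}(x)$ contains a pinned bond. Each such cube has at least $cb^d$ disjoint bonds, so
\begin{equation}
\mathbb P(x\text{ is not $0$-good})\le C\ell_0^de^{-cb^d}.
\label{p0}
\end{equation}

Suppose $x$ is $0$-good, and join $y\in\Lambda$ to a pinned bond within one of these cubes. By Cauchy--Schwarz, $u_y^2$ is at most $Cb$ times that cube's contribution to Eq.~\eqref{form} at $\lambda_*$. Summing over $y$ gives $K_\sigma|_\Lambda\ge cb^{-d-1}\ge c\ell_0^{-1/6}$, which again persists on $I$.

The Combes--Thomas bound \cite{AW} states that a symmetric nearest-neighbor matrix with bounded entries and lower bound $\delta\in(0,1]$ has inverse entries at most $(2/\delta)e^{-c\delta|y-z|}$. Thus
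\begin{equation}
|G_\sigma(y,z)|\le\ell_0\,e^{-3m|y-z|}.
\label{CT}
\end{equation}
Separating the boundary terms, any $g$ on $\Lambda_{\ell_0}(x)$ can be written on $\Lambda$ as
\begin{equation}
g=G_\sigma(K_\sigma g)+g^{\partial},\qquad |g^\partial_y|\le e^{-2m\ell_0}\max_{\Lambda_{\ell_0}(x)}|g|\quad\text{for }|y-x|\le\ell_0/4 .
\label{rep}
\end{equation}

\medskip\noindent\textbf{4. One substitution.}
In steps 4 and 5 we set $\lambda=\lambda_*$. A bond of the crystal contributes $\gamma(u_y-u_{y'})^2$ to Eq.~\eqref{form}, so solutions in the crystal are harmonic functions. After a substitution at $y$, each of its bonds contributes
\[
\gamma'(u_y-u_{y'})^2+\alpha u_y^2+\beta u_{y'}^2 ,
\]
where $\gamma',\alpha,\beta>0$ by Eq.~\eqref{triple}. Put
\begin{equation}
\nu=\gamma'+\beta-\gamma=(\phi_{st}-\phi_{s't})/M_t^2,\qquad |\nabla v|_y^2=\sum_{y'\sim y}(v_{y'}-v_y)^2 .
\end{equation}

\emph{Let an even site $y$ and its neighbors be crystalline and lie in $\Lambda$, the other sites being arbitrary. Let $T$ describe the substitution at $y$. There is a $\kappa=c/\ell_0$ such that every $v$ harmonic at $y$ satisfies}
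\begin{align}
(v,Tv)&\ge\kappa v_y^2+\frac{\gamma\nu}{\gamma+\nu}|\nabla v|_y^2,\label{low}\\
(v,Tv)&\le\nu|\nabla v|_y^2\qquad\text{if }v_y=0.\label{up}
\end{align}

To see this, complete the square:
\[
(v,Tv)=\min_w\,[(w,Kw)+(g,Vg)],\qquad g=v+w,
\]
where $w$ is supported in $\Lambda$. The choice $w=0$ gives Eq.~\eqref{up}.

For Eq.~\eqref{low}, split the values of $w$ on the neighbors of $y$ into their mean $\bar w$ and the remainder $w^\perp$, and do the same for $v$ and $g$. Harmonicity gives $g_y-\bar g=w_y-\bar w$. Hence $(g,Vg)$ and the bonds of $(w,Kw)$ at $y$ add up to
\[
2d\big[\gamma'(g_y-\bar g)^2+\alpha g_y^2+\beta(v_y+\bar w)^2\big]+\gamma|w^\perp|^2+\nu|v^\perp+w^\perp|^2 .
\]
The $2d$ straight rays from the neighbors of $y$ to the boundary contribute at least $c\bar w^2/\ell_0$, and all other bonds are nonnegative. The two terms containing $\bar w$ sum to at least $\kappa v_y^2$. Since $\gamma+\nu>0$, the two terms containing $w^\perp$ have minimum $\gamma\nu|v^\perp|^2/(\gamma+\nu)$. Finally, $|v^\perp|=|\nabla v|_y$.

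\medskip\noindent\textbf{5. Two substitutions.}
If $\nu<0$, then $T$ is indefinite, and $(v,Tv)$ can vanish although $v$ is large. The following statement replaces monotonicity.

\emph{Let $\tau$ be crystalline on $\Lambda_{3r}(z)\subset\Lambda$, and let $v$ be harmonic on $\Lambda_{2r}(z)$. Let $\theta^2$ be the largest value of $|(v,T_{\tau\tau'}v)|$ over all $\tau'$ obtained by one or two substitutions in $\Lambda_r(z)$. Then}
\begin{equation}
|v_z|\le\ell_0^C\theta .
\label{two}
\end{equation}

For $\nu\ge0$, apply Eq.~\eqref{low} at an even site $y$, equal or adjacent to $z$, with $|v_y|\ge|v_z|$.

For $\nu<0$, the idea is that a wave insensitive to substitutions must decay rapidly into the crystal, whereas a scattered wave decays only as a power. Let $y$ maximize $U^2=v_y^2+|\nabla v|_y^2$ over the even sites of $\Lambda_r(z)$. Let $T$ describe the substitution at $y$, and put $v'=v-G_\tau Tv$. On $\Lambda_{r-1}(z)$ we have $|v|\le2U$ and $|v'|\le\ell_0^CU$. Choose $z'=z\pm\lceil r/2\rceil e_1$ with $|z'-y|\ge r/2$.

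We first bound $g_{z'}$ for $g=v$ and $g=v'$. Both are harmonic on $\Lambda_{r/4}(z')$. At the even sites of this cube, Eqs.~\eqref{add} and \eqref{low} give $\kappa g^2\le C|\nabla g|^2+2\theta^2$. The mean of $g^2$ over the neighbors of a site equals $g^2+|\nabla g|^2/2d$. It is thus at least $g^2$ at odd sites, and at least $(1+c\kappa)g^2-C\theta^2$ at even sites.

Let $X_n$ be a simple random walk from $z'$, and let $N_n$ count its visits to even sites before time $n$. Until the walk leaves the cube,
\[
(1+c\kappa)^{-N_n}g(X_n)^2+Cn\theta^2
\]
is a submartingale. Stop it at the exit time or at $n=\lfloor r^{7/4}\rfloor$, whichever comes first. The exit comes first with probability at most $Ce^{-cr^2/n}$. Otherwise $\kappa N_n\ge cr^{1/4}$. Therefore
\begin{equation}
|v_{z'}|+|v'_{z'}|\le\ell_0^C\big(e^{-cr^{1/4}}U+\theta\big).
\label{small}
\end{equation}

We next bound the scattered wave from below. The matrix $K_\tau|_\Lambda$ is positive definite, with negative nearest-neighbor entries. Its inverse is therefore entrywise positive, and is at least the inverse of its restriction to $\Lambda_{2r}(z)$. The standard estimate for the random-walk Green's function \cite{Lawler} gives $G_\tau(y,z')\ge cr^{2-d}$.

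The function $h=G_\tau(\cdot,z')/G_\tau(y,z')$ is positive and harmonic on $\Lambda_{r/4}(y)$, with $h_y=1$. The Harnack and difference estimates \cite{Lawler} give $|\nabla h|_y\le C/r$. Hence $(h,Th)\ge\kappa/2$ by Eq.~\eqref{low}. Applying Eq.~\eqref{up} to $v-v_yh$ and expanding, we obtain
\[
2v_y(h,Tv)\ge\frac\kappa2v_y^2+|\nu|\,|\nabla(v-v_yh)|_y^2-\theta^2\ge c\kappa U^2-\theta^2 .
\]
On the other hand, $v_{z'}-v'_{z'}=G_\tau(y,z')(h,Tv)$. With Eq.~\eqref{small} this gives
\[
U^2\le\ell_0^C\big(e^{-cr^{1/4}}U^2+\theta U+\theta^2\big).
\]
For large $\ell_0$ the first term is absorbed on the left, and Eq.~\eqref{two} follows.

\medskip\noindent\textbf{6. Inserting a crystallite.}
Define two blocks in front of $x$,
\begin{align*}
Z(x)&=\{y:|y-x|\le10r,\ y_1-x_1\ge r\},\\
Z^\circ(x)&=\{y:|y-x|\le9r,\ y_1-x_1\ge2r\}.
\end{align*}

\emph{Let $x$ be $0$-good, let $K_\sigma u=0$ on $\Lambda$, and suppose that $u_x\ne0$ and $|u|\le2|u_x|$ on $Z(x)$. Then some $\sigma'$, equal to $\sigma$ outside $Z^\circ(x)$, satisfies}
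\begin{equation}
|(u,T_{\sigma\sigma'}u)|\ge e^{-Cr}u_x^2 .
\label{plant}
\end{equation}

Let $\tau$ be $\sigma$ with the crystal placed on $Z^\circ(x)$, and let $v=u^\tau$. By Eq.~\eqref{CT},
\[
|v_x-u_x|\le\ell_0^Ce^{-3mr}|u_x|\le|u_x|/2 .
\]
Moreover, $K_\tau v=0$ on $\Lambda_{\ell_0-2}(x)$, and $|v|\le\ell_0^C|u_x|$ on $Z(x)$. Take cone steps for $v$ from $x$ until the first coordinate has grown by at least $5r$. They end at a site $z$ with $\Lambda_{3r}(z)\subset Z^\circ(x)$ and $|v_z|\ge\Gamma^{-5r}|u_x|/2$.

At $\lambda=\lambda_*$, step 5 supplies a $\tau'$ with $|(v,T_{\tau\tau'}v)|\ge\ell_0^{-C}v_z^2$. The same holds on $I$, with an extra factor $1/2$, if $\varepsilon$ is small. Indeed, there are finitely many choices of $\tau$ and $z$ in the cluster, and $v/v_z$ is bounded by $e^{Cr}$ on $\Lambda_{3r}(z)$. A sequence of counterexamples with $\lambda\to\lambda_*$ would thus have a limit that contradicts step 5.

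By Eq.~\eqref{add}, either $\sigma'=\tau$ or $\sigma'=\tau'$ satisfies Eq.~\eqref{plant}.

\subsection{Increasing the cluster size}

\noindent\textbf{7. Good sites.}
Fix $\lambda\in I$, and set
\[
\ell_{k+1}=\ell_k^{20d},\qquad m_0=2m,\qquad m_{k+1}=m_k-1/\ell_k .
\]
Then $m_k\ge m$ for all $k$. A site $x$ is \emph{$k$-regular} if every $u$ with $Ku=0$ on $\Lambda_{\ell_k-1}(x)$ obeys
\begin{equation}
|u_x|\le e^{-m_k\ell_k}\max_{\Lambda_{\ell_k}(x)}|u| .
\label{reg}
\end{equation}
A $0$-good site is $0$-regular by Eq.~\eqref{rep}. For $k\ge1$, call $x$ \emph{$k$-good} if it is $k$-regular and $\Lambda_{\ell_k^3}(x)$ contains at most $\ell_{k-1}^{4d}$ sites that are $(k-1)$-bad. Here bad means not good. Whether $x$ is $k$-good depends only on the species in $\Lambda_{2\ell_k^3}(x)$.

At a $k$-good site, every function $g$ satisfies
\begin{equation}
|g_x|\le e^{-m_k\ell_k}\max_{\Lambda_{\ell_k}(x)}|g|+C_k\max_{\Lambda_{\ell_k-1}(x)}|Kg| .
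\label{inh}
\end{equation}
For $k=0$ we can take $C_0=\ell_0^C$, by Eq.~\eqref{rep}. For $k\ge1$ we can take $C_k=e^{C\ell_k}$, by subtracting the function in Eq.~\eqref{march} and using Eq.~\eqref{reg}.

Steps 8--10 prove by induction that
\begin{equation}
\mathbb P(x\text{ is $k$-bad})\le P_k:=\exp\big(-\ell_k^{1/(40d)}\big).
\label{msa}
\end{equation}
The case $k=0$ follows from Eq.~\eqref{p0}. For the induction we center the cluster at the origin and write
\[
\ell=\ell_k,\qquad L=\ell_{k+1},\qquad \eta=e^{-m_k\ell},\qquad J=\ell^4 .
\]

\medskip\noindent\textbf{8. Counting decaying solutions.}
Let $\Sigma_j=\{x:(j-1)\ell<|x|\le j\ell\}$ and $a_j(u)=\max_{\Sigma_j}|u|$. The shell $\Sigma_j$ is good if all its sites are $k$-good. A \emph{solution of order $j$} is a real function on $\Lambda_{j\ell}$ with $Ku=0$ on $\Lambda_{j\ell-1}$. If $j\ge2$ and $\Sigma_j$ is good, Eq.~\eqref{reg} shows that solutions of order $j+1$ satisfy
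\begin{equation}
a_j\le\eta\max(a_{j-1},a_{j+1}).
\label{three}
\end{equation}

A solution of order $j\ge2$ is \emph{decaying} if $a_j<a_{j-1}$. Let $n_j$ be the largest dimension of a linear space whose nonzero elements are all decaying solutions of order $j$. It depends only on the species in $\Lambda_{j\ell}$, and has two properties.

First, \emph{$n_j$ is at most the number of $k$-bad sites in $\Lambda_{j\ell}$.} A decaying solution attains its largest modulus in $\Lambda_{(j-1)\ell}$, and by Eq.~\eqref{reg} it does so at a bad site. Restriction to the bad sites is therefore injective on such a space.

Second, \emph{$n_{j+1}\le n_j$ if $\Sigma_j$ is good.} If $a_{j+1}<a_j$, then Eq.~\eqref{three} forces $0<a_j\le\eta a_{j-1}$. The restriction to $\Lambda_{j\ell}$ is thus nonzero and decaying.

For $j\ge2$ and $(j+J)\ell\le L$, let $\Omega_j$ be the event that $\Sigma_j,\dots,\Sigma_{j+J}$ are good and $n_{j+J}=n_j\ge1$. On $\Omega_j$, choose a space $E$ of decaying solutions of order $j+J$ with dimension $n_j$. Iterating the preceding argument gives
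\begin{equation}
a_j(u)\le\eta\,a_{j-1}(u),\qquad a_{j+i}(u)\le\eta^i a_{j-1}(u)\quad(0\le i\le J),\qquad u\in E.
\label{decay}
\end{equation}

The space $E$ approximates every strongly decaying solution. \emph{If $v$ has order $j$ and $a_j(v)\le\eta a_{j-1}(v)$, then some $u\in E$ satisfies}
\begin{equation}
a_{j-1}(v-u)\le a_j(v-u),\qquad a_{j-1}(v-u)\le\tfrac12a_{j-1}(v).
\label{match}
\end{equation}
This is trivial if $v$ is the restriction of an element of $E$. Otherwise, adjoining $v$ to these restrictions gives a space of dimension $n_j+1$. It must contain a nonzero element that is not decaying, which we can scale to the form $v-u$. This is the first inequality. Combining it with Eq.~\eqref{decay} gives $a_{j-1}(v-u)\le2\eta a_{j-1}(v)+\eta a_{j-1}(v-u)$, and the second inequality follows.

\medskip\noindent\textbf{9. The count is unlikely to stay constant.}
\emph{Conditionally on any choice of the species in $\Lambda_{j\ell+2\ell^3}$,}
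\begin{equation}
\mathbb P(\Omega_j)\le1-\ell^{-5d}.
\label{drop}
\end{equation}

Choose $k_0\ge1$ so that $2(23\ell_k^4)^dc_{\min}^{-(19r)^d}\le\ell_k^{5d}$ for all $k\ge k_0$.

For $k<k_0$ the event $\Omega_j$ is empty. At $\lambda_*$, Eq.~\eqref{form} implies the maximum principle: a solution is bounded by its largest boundary modulus. For small $\varepsilon$ the same holds on $I$, up to a factor $2$, on all cubes of radius at most $\ell_{k_0}$. This is incompatible with Eq.~\eqref{decay}.

Now let $k\ge k_0$, and suppose that $\Omega_j$ is compatible with the conditioned species. There is then a solution $v$ of order $j$ with $a_{j-1}(v)=1$ and $a_j(v)\le\eta$. Fix such a $v$, and a site $y\in\Sigma_{j-1}$ with $|v_y|=1$. Both choices depend only on the conditioned species. By symmetry we may assume $y_1=|y|$. We shall show that every $\sigma\in\Omega_j$ can be moved out of $\Omega_j$ by changing one block $Z^\circ(x)$ with $|x-y|\le11J$.

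\emph{(a) Choice of $x$.} Given $\sigma\in\Omega_j$, take $u\in E$ as in Eq.~\eqref{match}. Then $|u_y|\ge1/2$, and $|u|\le2$ on $\Sigma_{j-1},\dots,\Sigma_{j+J}$. Call a site $x$ \emph{clear} if, for each $1\le i\le k$, all sites of $\Lambda_{\ell_i^2}(x)$ are $(i-1)$-good.

Take $3\ell^3$ cone steps from $y$ in the direction $e_1$, which leads out of the conditioned cube. From there build a path by the following rules.
\begin{itemize}
\item If the current site $x$ is not clear, take a cone step.
\item If it is clear and some $x'\in Z(x)$ has $|u_{x'}|>2|u_x|$, jump to $x'$.
\item Otherwise stop.
\end{itemize}
Each move increases the first coordinate, and its length is at most ten times this advance. Until the total advance reaches $J$, the path stays within $11J$ of $y$, and hence in the good shells.

We count the sites on this part of the path that are not clear. Assign to each the largest $i$ for which the condition fails. Such a site is $i$-good and lies within $\ell_i^2$ of an $(i-1)$-bad site.

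Divide the range of the first coordinate into at most $40J/\ell_i^3$ intervals of length at most $\ell_i^3/20$. If an interval contains a site $x$ of type $i$, all the bad sites relevant to that interval lie in $\Lambda_{\ell_i^3}(x)$. There are at most $\ell_{i-1}^{4d}$ of them, and each is within $\ell_i^2$ of at most $3\ell_i^2$ path sites. The number of sites that are not clear is thus at most
\[
120J\sum_{i\ge1}\ell_{i-1}^{4d}/\ell_i\le J/\ell_0^2 .
\]

If the advance reached $J$, there would be at least $J/(20r)$ jumps. The final value of $|u|$ would be at least
\[
\tfrac12\,\Gamma^{-3\ell^3-J/\ell_0^2}\,2^{J/(20r)}>2,
\]
which is impossible. The path therefore stops at a clear site $x$ with
\begin{equation}
|x-y|\le11J,\qquad |u_x|\ge e^{-J},\qquad \max_{Z(x)}|u|\le2|u_x|.
\label{site}
\end{equation}
Step 6 now gives a configuration $\sigma'$ satisfying Eq.~\eqref{plant}. It agrees with $\sigma$ on the conditioned cube. Write $V=K_{\sigma'}-K_\sigma$ and $T=T_{\sigma\sigma'}$.

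\emph{(b) The configuration $\sigma'$ is not in $\Omega_j$.} Suppose that it is. Apply Eq.~\eqref{match} for $\sigma'$ to the restriction of $u$. We obtain a solution $u'$ for $\sigma'$, of order $j+J$, such that $g=u'-u$ satisfies $a_{j-1}(g)\le a_j(g)$. By Eq.~\eqref{decay}, $a_{j+J}(u)\le2\eta^J$ and $a_{j+J}(u')\le3\eta^J$.

Sum $uK_{\sigma'}u'-u'K_\sigma u=0$ over $\Lambda_{(j+J)\ell-1}$. Only $(u,Vu')$ and boundary terms remain. Using Eq.~\eqref{site} and $m\ell\ge\ell^{4/5}$, we find
\begin{equation}
|(u,Vu')|\le CL^d\eta^{2J}\le e^{-\ell}u_x^2 .
\label{wr}
\end{equation}

We next compare $(u,Vu')$ with $(u,Tu)$. We have $K_\sigma g=-Vu'$. Put $\xi=\max|Vu'|+5\eta^J$. Apply Eq.~\eqref{inh} where $|g|$ is largest on $\Sigma_j\cup\dots\cup\Sigma_{j+J-1}$. Since $a_{j-1}(g)\le a_j(g)$, this maximum is at most $2C_k\xi$. In particular,
\begin{equation}
\max_{\Lambda_{\ell_i^2}(x)}|g|\le3C_i\xi
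\label{desc}
\end{equation}
holds for $i=k$.

Suppose Eq.~\eqref{desc} holds for some $i\ge1$. Because $x$ is clear, we may iterate Eq.~\eqref{inh} at level $i-1$ for $\lfloor\ell_i^2/(2\ell_{i-1})\rfloor$ steps, starting anywhere in $\Lambda_{\ell_{i-1}^2}(x)$. The resulting bound is
\[
3C_ie^{-m\ell_i^2/3}\xi+2C_{i-1}\xi\le3C_{i-1}\xi .
\]
Thus Eq.~\eqref{desc} holds down to $i=0$.

Equation \eqref{rep} now reads $(1+G_\sigma V)u'=u+g^\partial$, with $|g^\partial|\le\ell_0^Ce^{-2m\ell_0}\xi$ on $Z(x)$. By Eq.~\eqref{add},
\[
Vu'=Tu+Tg^\partial .
\]
Since $\eta^J\le|u_x|$, this gives $\xi\le\ell_0^C(|u_x|+e^{-2m\ell_0}\xi)$, and hence $\xi\le\ell_0^C|u_x|$. Taking the scalar product with $u$ and using Eq.~\eqref{wr}, we obtain
\[
|(u,Tu)|\le\big(e^{-\ell}+\ell_0^Ce^{-2m\ell_0}\big)u_x^2 .
\]
This contradicts Eq.~\eqref{plant}, because $m\ell_0=\ell_0^{4/5}\gg r$.

\emph{(c) Probability.} For a fixed $x$, consider the configurations that can be placed outside $\Omega_j$ by changing $Z^\circ(x)$. By independence, their conditional probability is at most $c_{\min}^{-(19r)^d}[1-\mathbb P(\Omega_j)]$. By (a) and (b), at most $(23J)^d$ such sets cover $\Omega_j$. The choice of $k_0$ gives Eq.~\eqref{drop}.

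\medskip\noindent\textbf{10. Closing the induction.}
We discard two events.

The first is that $\Lambda_{L^3}$ contains more than $\ell^{4d}$ sites that are $k$-bad. Among these one can select $\ell$ sites at mutual distances above $4\ell^3$, and such sites are bad independently. The probability is at most $[(3L^3)^dP_k]^\ell\le e^{-\ell}$.

The second is that, for some $j$, a run of $\ell^{5d+1}$ successive events $\Omega_j,\Omega_{j+J},\dots$ occurs. The event $\Omega_j$ is determined by the species in $\Lambda_{(j+J)\ell+2\ell^3}$. We can therefore apply Eq.~\eqref{drop} repeatedly, and the probability is at most $Le^{-\ell}$.

Outside these events, $n_j\le\ell^{4d}$. Along good shells, a positive $n_j$ drops at least once in every $\ell^{5d+1}J$ shells. Hence $n_j=0$ whenever $j\ge W+2$ and $\Sigma_{j-W},\dots,\Sigma_j$ are good, where $W=\ell^{9d+5}$. At most $(\ell^{4d}+1)(W+1)\le4\ell^{13d+5}$ indices $1\le j<L/\ell$ fail this condition.

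Let $Ku=0$ on $\Lambda_{L-1}$. At an index that satisfies the condition, $a_{j-1}\le a_j$, so Eq.~\eqref{three} gives $a_j\le\eta a_{j+1}$. At any index, outward cone steps give $a_j\le\Gamma^\ell a_{j+1}$, and also $|u_0|\le\Gamma a_1$. Multiplying these inequalities,
\[
|u_0|\le e^{-m_kL+C\ell^{13d+6}}a_{L/\ell}\le e^{-m_{k+1}L}\max_{\Lambda_L}|u| .
\]
The origin is thus $(k+1)$-good, except with probability $(L+1)e^{-\ell}\le P_{k+1}$. This proves Eq.~\eqref{msa}.

\medskip\noindent\textbf{11. All frequencies at once.}
We use the rational dependence of a cluster on $\lambda$, in the spirit of Ref.~\onlinecite{Chul}. Let $F(\lambda)$ be the part of $K$ with rows in $\Lambda_{\ell_k-1}(x)$ and columns in $\Lambda_{\ell_k}(x)$. It has full row rank by Eq.~\eqref{march}. Therefore
\[
\chi_x(\lambda)=\max_{Fu=0,\ \|u\|_2=1}u_x^2=1-\big(\delta_x,F^{\mathsf T}(FF^{\mathsf T})^{-1}F\delta_x\big)
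\]
is a rational function of degree at most $C\ell_k^d$, with no pole in $I$.

The set $\mathcal B_x=\{\lambda\in I:\chi_x(\lambda)\ge4e^{-2m\ell_k}\}$ is a union of at most $C\ell_k^d$ closed intervals or points. By Eq.~\eqref{msa}, it contains a given $\lambda$ with probability at most $P_k$. For $\lambda\in I\setminus\mathcal B_x$, every solution satisfies
\begin{equation}
|u_x|\le2e^{-m\ell_k}\Big(\sum_{z\in\Lambda_{\ell_k}(x)}u_z^2\Big)^{1/2}.
\label{quiet}
\end{equation}

If $|x-y|>2\ell_k$, the sets $\mathcal B_x$ and $\mathcal B_y$ are independent. They can meet only if one contains an endpoint of the other. Conditioning on each in turn gives
\begin{equation}
\mathbb P(\mathcal B_x\cap\mathcal B_y\ne\emptyset)\le C\ell_k^dP_k .
\label{pair}
\end{equation}

\section{Results and discussions}

We measure localization in a spectral window $I$ by the correlator
\[
Q_I(x,y)=\sup_{|f|\le1}\big|\big(\delta_x,f(\mathcal D)\mathbf 1_I(\mathcal D)\delta_y\big)\big|\le1 .
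\]
The choice $f(\lambda)=\cos(t\sqrt\lambda)$ shows its meaning. At all times, it bounds the motion that the modes in $I$ carry from $y$ to $x$.

\medskip\noindent\textbf{Theorem.} \emph{Let $d\ge2$, and let the masses, force constants and concentrations be arbitrary and positive.}

\emph{(a) If the alloy is not matched, there are $\varepsilon,\mu,\zeta,C>0$ with the following properties. Almost surely, $I=[\lambda_*-\varepsilon,\lambda_*]$ lies in the spectrum, the spectrum in $I$ is pure point, and each of its eigenvectors obeys $|\psi_x|\le C_\psi e^{-\mu|x|}$. Moreover,}
\begin{equation}
\mathbb E\,Q_I(x,y)\le Ce^{-|x-y|^\zeta}.
\label{loc}
\end{equation}

\emph{(b) If the alloy is matched, then for every window $I=[\lambda_*-\varepsilon,\lambda_*]$ and all large $R$,}
\begin{equation}
\sum_{|y|>R}\mathbb E\,Q_I(0,y)\ge cR^{-d}.
\label{deloc}
\end{equation}

\medskip
We start with the matched alloy, which also provides an exact benchmark for numerical methods. At $\lambda_*$ the second term of Eq.~\eqref{form} vanishes on every bond. Thus, in every configuration,
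\begin{equation}
S(\lambda_*-\mathcal D)S=\widetilde{\mathcal D},
\label{dual}
\end{equation}
where $\widetilde{\mathcal D}$ is the dynamical matrix of the alloy with masses $1/M_x$ and force constants $\gamma_{xy}$. The highest modes are staggered copies of the acoustic modes of this dual alloy.

For a binary alloy, Eq.~\eqref{matched} reads
\begin{equation}
\frac{\phi_{AA}}{M_A}=\frac{\phi_{BB}}{M_B},\qquad \frac2{\phi_{AB}}=\frac1{\phi_{AA}}+\frac1{\phi_{BB}} .
\label{binary}
\end{equation}
Multiplying the dual masses and force constants by $M_AM_B$ gives the original alloy with A and B interchanged. The average and typical densities of states, as functions of $\omega^2$, are therefore invariant under the combined change $\omega^2\to\lambda_*-\omega^2$, $c_B\to1-c_B$.

To prove part (b), let $\psi$ be the projection of $\delta_0$ onto the window $[\lambda_*-\delta,\lambda_*]$, with $\delta=c_1R^{-2}<\varepsilon$. Put $v=M^{1/2}S\psi$. Equation \eqref{form} gives $\|\nabla v\|_2\le C\sqrt\delta\,\|v\|_2$. Comparing $v$ with its translate by $3Re_1$ gives
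\[
\|v\|_2\le2\|v\mathbf 1_{|y|>R}\|_2+3R\|\nabla v\|_2 .
\]
For a small constant $c_1$, it follows that $\sum_{|y|>R}\psi_y^2\ge c\|\psi\|_2^2$.

The average $\mathbb E\|\psi\|_2^2$ is the number of modes per site in the window. Tent functions on separated cubes of side $CR$ have Rayleigh quotient below $\delta$ for the dual alloy. By the min--max principle, this number is at least $cR^{-d}$. Since $Q_I(0,y)\ge|\psi_y|\ge\psi_y^2$, Eq.~\eqref{deloc} follows.

Part (a) follows from Eq.~\eqref{pair} by the arguments of Refs.~\onlinecite{vDK,GK}, which we include. Step 1 shows that $I$ lies in the spectrum. By the Borel--Cantelli lemma, almost surely and for all large $k$, the sets $\mathcal B_x$ and $\mathcal B_y$ are disjoint whenever $x,y\in\Lambda_{10\ell_{k+1}}$ and $|x-y|>2\ell_k$.

The spectral measures of $\mathcal D$ are carried by those $\lambda$ for which $Ku=0$ has a nonzero, polynomially bounded solution \cite{AW}. Take such a solution with $\lambda\in I$, and a site $x_0$ where it does not vanish. For large $k$, Eq.~\eqref{quiet} fails at $x_0$, so $\lambda\in\mathcal B_{x_0}$. Equation \eqref{quiet} then holds at all $x$ with $3\ell_k\le|x|\le10\ell_{k+1}$.

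For $6\ell_k\le|y|\le6\ell_{k+1}$ we iterate it $\lfloor|y|/(2\ell_k)\rfloor$ times, gaining at least $e^{-m\ell_k/2}$ each time. This gives $|u_y|\le C_ue^{-m|y|/7}$. Every such solution is thus an exponentially localized eigenvector, and the spectrum in $I$ is pure point.

For Eq.~\eqref{loc}, choose $k$ with $2\ell_k<|x-y|\le2\ell_{k+1}$; shorter distances are absorbed in $C$. If $\mathcal B_x\cap\mathcal B_y=\emptyset$, every eigenvector in $I$ satisfies Eq.~\eqref{quiet} at $x$ or at $y$, up to a constant from the masses. For an orthonormal eigenbasis, the Cauchy--Schwarz and Bessel inequalities give
\[
Q_I(x,y)\le\sum_n|\psi_n(x)\psi_n(y)|\le C\ell_k^{d/2}e^{-m\ell_k}.
\]
Adding the probability in Eq.~\eqref{pair} proves Eq.~\eqref{loc} for any $\zeta<1/(800d^2)$. This completes the proof of the theorem.

The theorem also determines the quantity that the TMDCA approximates. Let $\rho_\delta(\lambda)=\pi^{-1}\mathrm{Im}\,(\delta_0,(\mathcal D-\lambda-i\delta)^{-1}\delta_0)$. In case (a), for almost every $\lambda\in I$, we have $\rho_\delta\to0$ almost surely as $\delta\to0$, because the spectrum is pure point. For almost every $\lambda$ the average $\mathbb E\rho_\delta$ stays bounded, since it is the Poisson integral of a probability measure. Hence $\sqrt{\rho_\delta}$ is uniformly integrable, and Jensen's inequality gives
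\[
\exp\big(\mathbb E\ln\rho_\delta\big)\le\big(\mathbb E\sqrt{\rho_\delta}\big)^2\longrightarrow0 .
\]
The exact typical density of states therefore vanishes almost everywhere in $I$, although $I$ has positive average spectral weight.

We can now describe the interplay of the two kinds of disorder at the upper edge. Mass disorder alone always localizes it, and so does FC disorder alone, since neither satisfies Eq.~\eqref{matched}. Together they cancel under Eq.~\eqref{matched}, however large the mass ratio, and in no other case. In a binary alloy it is not enough that the two pure crystals have the same frequencies. The mixed bond must also be the harmonic mean of the pure bonds. In particular, the common choice $\phi_{AB}=(\phi_{AA}+\phi_{BB})/2$ gives a localized edge whenever any disorder is present.

Table~\ref{tab} evaluates Eq.~\eqref{lst} for three parameter sets of Ref.~\onlinecite{Mondal}. All three have a localized upper edge at every concentration $0<c_B<1$. The last row shows that changing only $\phi_{AB}$ in the third set produces a matched alloy.

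\begin{table}[h]
\caption{Edge values $\lambda_{st}$ for $d=3$ and $M_A=\phi_{AA}=1$.}
\label{tab}
\begin{ruledtabular}
\begin{tabular}{lccccccc}
Alloy & $M_B$ & $\phi_{AB}$ & $\phi_{BB}$ & $\lambda_{AA}$ & $\lambda_{AB}$ & $\lambda_{BB}$ & Case\\
\hline
Hard and soft particles & 0.99 & 0.3 & 0.1 & 12 & 3.62 & 1.21 & (a)\\
Vacancy model & 0.05 & 0.15 & 0.15 & 12 & 18.9 & 36 & (a)\\
Light, soft guest & 0.1 & 0.3 & 0.1 & 12 & 19.8 & 12 & (a)\\
Matched variant & 0.1 & $2/11$ & 0.1 & 12 & 12 & 12 & (b)
\end{tabular}
\end{ruledtabular}
\end{table}

The non-monotone case $\nu<0$ occurs for ordinary parameters. Take $M_B=M_A/3$, roughly the ratio for Ni in Pt, with $\phi_{BB}=1$, $1<\phi_{AA}<2$ and the arithmetic mean for $\phi_{AB}$. The edge then belongs to the light, soft crystal. A substituted A atom is both heavier and more stiffly bound, so its $T$ matrix is indefinite. Step 5 is what covers such alloys.

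\section{Conclusions}

The upper phonon band edge of a scalar harmonic alloy is dynamically localized, in the sense of Eq.~\eqref{loc}, if and only if the force constants are not proportional to the reduced masses. This holds in every dimension $d\ge2$, for any finite number of species, at all concentrations, and with the sum rule imposed exactly. At this edge, the criterion replaces the numerical evidence of Ref.~\onlinecite{Mondal} on cooperation and competition by a theorem. It also takes edge localization for two-valued disorder beyond the on-site potentials of Refs.~\onlinecite{DS,LZ,LLZ}, to disorder that enters the bonds and has no definite sign.

The window given by the proof is narrow, and we have not estimated its width. The method does not locate the mobility edge, and says nothing about the modes of the boson peak. For matched alloys we have proved the duality \eqref{dual} and the failure of rapid decay, but not the existence of continuous spectrum. By the duality, that question is the same as the question of extended acoustic modes in the dual alloy. Coupled phonon branches would require a replacement for the positivity used in step 5.

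\section*{References}
\begin{thebibliography}{99}
\bibitem{And} P. W. Anderson, Phys. Rev. \textbf{109}, 1492 (1958).
\bibitem{Pinski} S. D. Pinski, W. Schirmacher, and R. A. R\"omer, EPL \textbf{97}, 16007 (2012).
\bibitem{MG} C. Monthus and T. Garel, Phys. Rev. B \textbf{81}, 224208 (2010).
\bibitem{HG} I. F. Herrera-Gonz\'alez, arXiv:2601.09683 (2026).
\bibitem{ICPA} S. Ghosh, P. L. Leath, and M. H. Cohen, Phys. Rev. B \textbf{66}, 214206 (2002).
\bibitem{Mondal} W. R. Mondal, T. Berlijn, M. Jarrell, and N. S. Vidhyadhiraja, arXiv:1904.05324 (2019).
\bibitem{Multi} W. R. Mondal \emph{et al.}, arXiv:2411.10643 (2024).
\bibitem{ZCM} R. Zhang, Z. Cheng, and C. A. Marianetti, arXiv:2612.02933 (2026).
\bibitem{FS} J. Fr\"ohlich and T. Spencer, Commun. Math. Phys. \textbf{88}, 151 (1983).
\bibitem{vDK} H. von Dreifus and A. Klein, Commun. Math. Phys. \textbf{124}, 285 (1989).
\bibitem{FK} A. Figotin and A. Klein, J. Stat. Phys. \textbf{76}, 985 (1994).
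\bibitem{BK} J. Bourgain and C. E. Kenig, Invent. Math. \textbf{161}, 389 (2005).
\bibitem{DS} J. Ding and C. K. Smart, Invent. Math. \textbf{219}, 467 (2020).
\bibitem{LZ} L. Li and L. Zhang, Duke Math. J. \textbf{171}, 327 (2022).
\bibitem{LLZ} L. Li, S. Liu, and L. Zhang, arXiv:2609.30209 (2026).
\bibitem{KN} F. Klopp and S. Nakamura, arXiv:0804.4079 (2008); arXiv:0903.2105 (2009).
\bibitem{Imbrie} J. Z. Imbrie, arXiv:1705.01916 (2017).
\bibitem{LSZ} S. Liu, Y. Shi, and Z. Zhang, arXiv:2604.18989 (2026).
\bibitem{AW} M. Aizenman and S. Warzel, \emph{Random Operators} (American Mathematical Society, Providence, 2015), Chaps. 7 and 10.
\bibitem{Lawler} G. F. Lawler, \emph{Intersections of Random Walks} (Birkh\"auser, Boston, 1991), Secs. 1.5--1.7.
\bibitem{Chul} V. Chulaevsky, J. Stat. Phys. \textbf{154}, 1391 (2014).
\bibitem{GK} F. Germinet and A. Klein, Commun. Math. Phys. \textbf{222}, 415 (2001).
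\end{thebibliography}

\end{document}
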